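\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}[subsection]
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemm}[definition]{Lemma}
\newtheorem{theo}[definition]{Theorem}
\newenvironment{proo}{{\flushleft \bf Proof :}}{\hfill $\square$ \vspace{4mm}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Bun}{Bun}
\def\fg{\mathfrak g} \def\ft{\mathfrak t} \def\fb{\mathfrak b}
\def\fs{\mathfrak s} \def\fc{\mathfrak c} \def\fp{\mathfrak p}
\def\fm{\mathfrak m} \def\fu{\mathfrak u} \def\fv{\mathfrak v}
\def\fn{\mathfrak n}
\def\bZ{\mathbb Z} \def\bQ{\mathbb Q} \def\bF{\mathbb F}
\def\bA{\mathbb A} \def\Gm{\mathbb G_m}
\def\cA{\mathcal A} \def\cM{\mathcal M} \def\cO{\mathcal O}
\def\cS{\mathcal S} \def\cV{\mathcal V} \def\cZ{\mathcal Z}
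\def\reg{\mathrm{reg}}

\begin{document}

\begin{center}
{\bf \Large On the adjoint quotient stack and the Hitchin}

\medskip

{\bf \Large morphism over arbitrary base schemes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
{\bf Abstract}
\end{center}

Let $G$ be a split reductive group scheme with Lie algebra $\fg$. We show that
the adjoint quotient $\fg/G$ is the coarse moduli space of a smooth stack $\fc$
over $\bZ$ which receives a flat morphism from $\fg$. The Kostant section and
the regular centralizer exist over $\fc$ with no prime inverted. Over the
function field of a curve, the points of $\fc$ classify the cocharacter-closed
adjoint orbits. We deduce semistable reduction for $G$-Higgs bundles over any
noetherian base: the Hitchin morphism, taken with values in the sections of
$\fc$, is universally closed. For the classical Hitchin morphism in
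characteristic $p$, this holds exactly when $p$ is not a torsion prime of $G$.

\section{Introduction}

Let $G$ be a split reductive group scheme over $\bZ$, with Lie algebra $\fg$,
maximal torus $T$ and Weyl group $W$. Chaput and Romagny \cite{CR} studied the
adjoint quotient $\fg/G$ over an arbitrary base. They proved that it equals
$\ft/W$ for simple groups other than $Sp_{2n}$. They also found that, for the
orthogonal groups, it need not be flat and need not commute with base change.

Away from the torsion primes of $G$, the classical theory survives. The quotient
is an affine space (Demazure \cite{De}). The Kostant section \cite{Ko}, and the
description of the regular elements as a gerbe (Donagi and Gaitsgory \cite{DG},
Ng\^o \cite{Ng}), were extended to such bases, under mild further hypotheses, by
Riche \cite{Ri} and by Bouthier and \v Cesnavi\v cius \cite{BC}. At a torsion
prime the picture breaks down; for instance, the centralizer of a regular
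nilpotent element is not flat (Cotner \cite{Co}).

A principal use of the adjoint quotient is to define the Hitchin morphism, whose
basic property is properness on the semistable locus. This is due to Nitsure
\cite{Ni} for $GL_n$ and to Faltings \cite{Fa} for reductive groups in
characteristic $0$; see also \cite{AHH}. In positive characteristic it is known
for $GL_n$ (Langer \cite{La}) and under a low height hypothesis on $G$
(Fernandez Herrero and Zhang \cite{HZ}). Chaudouard and Laumon \cite{CL} treat
generically regular semisimple Higgs fields in large characteristic. We know of
no earlier result at the torsion primes.

In this paper we remove all restrictions on the characteristic. To do so one
must change the quotient. Let $B,B^-$ be opposite Borel subgroups containing
$T$, let $U$ be the unipotent radical of $B^-$, and let $e\in\fb$ be a sum of
simple root vectors. We consider the quotient stack
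$$
\fc=[(e+\fb^-)/U]
$$
and the obvious morphism $\kappa:\fc\to[\fg/G]$. Kostant proved that
$\fc_\bQ=\fg_\bQ/G$. Our first result is that $\fc$ plays the role of the
adjoint quotient over $\bZ$ (subsection~\ref{levi} and section~\ref{char}):

\bigskip

\noindent {\bf Theorem 1}
{\em The stack $\fc$ is smooth over $\bZ$ with finite diagonal, and it has a
finite locally free cover $\ft\to\fc$ of degree $|W|$. The quotient map of
$\fg_\bQ$ extends uniquely to a morphism $\chi:[\fg/G]\to\fc$. Moreover:

{\rm (i)} $\chi$ is flat and $\kappa$ is a section of $\chi$;

{\rm (ii)} over $\fc$, the stack $[\fg^\reg/G]$ of regular elements is the
classifying stack of a flat commutative affine group scheme $J$;

{\rm (iii)} for every ring $A$, the coarse moduli space of $\fc_A$ is $\fg_A/G$;

{\rm (iv)} $\fc$ is a scheme over $\bZ_{(p)}$ if and only if $p$ is not a torsion
prime of $G$.}

\bigskip

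The formation of $\fc$, $\chi$, $\kappa$ and $J$ commutes with base change by
construction. Thus the defects found in \cite{CR} appear only on passing to the
coarse space. Over an imperfect field, $\chi$ carries more information than the
invariant polynomials. For function fields of curves we determine exactly what
it records (theorem~\ref{orbits}):

\bigskip

\noindent {\bf Theorem 2}
{\em Let $F$ be the function field of a curve over an algebraically closed field.
Then $\chi$ induces a bijection from the cocharacter-closed $G_{\ad}(F)$-orbits in
$\fg(F)$ to the isomorphism classes of objects of $\fc(F)$. An element of $\fg(F)$
that lies in the Lie algebra of no proper parabolic $F$-subgroup is conjugate to
an element of $(e+\fb^-)(F)$.}

\bigskip

Now let $S$ be a noetherian scheme, $C\to S$ a smooth projective curve with
geometrically connected fibres of genus $g$, and $L$ a line bundle on $C$. Let
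$\cM^{ss}_d$ be the stack of semistable $L$-twisted $G$-Higgs bundles of degree
$d\in\pi_1(G)$. Let $\cA$ be the stack of sections over $C$ of the twist of $\fc$
by $L$. It is of finite type with finite diagonal, and $\chi$ induces
$h:\cM^{ss}_d\to\cA$. Our main result is the following
(theorems~\ref{ssred} and~\ref{failure}):

\bigskip

\noindent {\bf Theorem 3}
{\em {\rm (i)} For all $G,S,C,L$ and $d$, the morphism $h:\cM^{ss}_d\to\cA$ is of
finite type and universally closed.

{\rm (ii)} Let $S$ be the spectrum of an algebraically closed field of
characteristic $p$. Assume that $\deg L$ is even, positive and at least $2g-2$.
Then the classical Hitchin morphism, defined by means of $\fg/G$, is universally
closed on all the $\cM^{ss}_d$ if and only if $p$ is not a torsion prime of $G$.}

\bigskip

Part (ii) applies to the canonical bundle when $g\ge2$. It shows that Faltings'
theorem, in its usual form, is false at every torsion prime, and part (i) gives
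the form in which it is true. We work with stacks throughout. We do not construct
moduli spaces, and we do not address the flatness of $h$.

The proofs have three new ingredients. First, $\chi$ is defined in codimension
$1$ and then extended by a purity statement, which we deduce from the existence
of big Cohen--Macaulay algebras. Second, we control the non-regular elements of
$\fg(F)$ by deforming them to regular semisimple ones and specializing back
through the Cartan decomposition. Third, a dimension count gives semistable
reduction without Behrend's conjecture on the canonical reduction, which fails in
small characteristic.

Several ideas come from earlier work. The use of the Kostant section to extend
Higgs bundles goes back to \cite{Fa} and \cite{CL}. The Cartan decomposition is
used as in the notion of S-completeness of \cite{AHH}. Our treatment of canonical
reductions follows Behrend \cite{Be} and Halpern-Leistner \cite{HL}. Semistable
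reduction for bundles without Higgs field in small characteristic is due to
Heinloth \cite{He1}. Morrissey and Ng\^o have proposed to replace affine quotients
by stacks built from the regular locus (see \cite{HM}); here the point is that
$\chi$ is defined on all of $\fg$.

The paper is organized as follows. The rest of this section fixes notations and
proves a lemma on parabolic subalgebras. Section~\ref{stack} contains the first
properties of $\fc$. Theorems 1 and 2 are proved in sections~\ref{char}
and~\ref{fields}. Sections~\ref{hitchin} and~\ref{classical} prove the two parts
of theorem~3.

\subsection{General notations}

If a group scheme $H$ acts on an affine scheme $X$, then $[X/H]$ is the quotient
stack, $X/H$ is the spectrum of the ring of invariants, and $H_x$ is the
scheme-theoretic stabilizer of a point $x$. We often use that a morphism of
regular schemes is flat when its fibres have the expected dimension.

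\subsection{Notations on group schemes}
\label{notations}

We write $r$ for the rank of $G$ and $gx$ for the adjoint action. We put
$\fu=\Lie U$ and $\fs=e+\fb^-$, and we let $\fn$ be the nilradical of $\fb$. A
standard parabolic subgroup is written $P=MV\supset B$, with Levi factor
$M\supset T$ and unipotent radical $V$; the Lie algebras are $\fp,\fm,\fv$. The
objects attached to $M$ are $\fs_M,U_M,\fc_M$. In particular $\fc_T=\ft$.

Let $\check\rho:\Gm\to T_{\ad}$ be the half-sum of the positive coroots. We let
$a\in\Gm$ act on $\fs$ by $x\mapsto a\cdot\check\rho(a)^{-1}x$, and on $U$ by
conjugation by $\check\rho(a)^{-1}$. These actions contract $\fs$ to $e$ and $U$
to $1$, and they define an action of $\Gm$ on $\fc$. We put $\Sigma=U_e$.

Following \cite{BC}, we call $G$ {\em root-smooth} if no root is divisible by a
prime in $X^*(T)$. This property passes to Levi subgroups. If $Z$ is the centre
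of $G$, then $G'=(G\times T)/Z$ is root-smooth, because its centre is a torus.
The groups $G\subset G'$ have the same derived group, the same adjoint group and
the same $U$. Moreover $\fg,\fs,\fc$ are the fibres at $0$ of the natural maps
from $\fg',\fs',\fc'$ to $\Lie(G'/G)$.

A geometric point of $\fg$ is {\em regular semisimple} if it is conjugate to some
$t\in\ft$ with $d\alpha(t)\neq0$ for all roots $\alpha$. It is then also conjugate
to $e+t$. These elements form the nonvanishing locus of a homogeneous polynomial,
the discriminant. If $G$ is root-smooth, they exist in every characteristic.

The {\em torsion primes} of $G$ are the primes dividing the order of the
fundamental group of the derived group, together with: $2$ if there is a factor
of type $B_{\ge3}$, $D_{\ge4}$ or $G_2$; $2,3$ for $F_4,E_6,E_7$; and $2,3,5$ for
$E_8$ (see \cite{De}, \cite{St}).

We use two facts due to Kostant \cite{Ko}. The morphism $\fc_\bQ\to\fg_\bQ/G$ is an
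isomorphism. The action map $G\times\fs\to\fg$ is smooth over $\bQ$, and the
complement of its image in $\fg_\bQ$ has codimension at least $2$. We write
$\chi_\bQ:\fg_\bQ\to\fc_\bQ$ for the quotient map.

\subsection{Parabolic subalgebras that meet the slice}

\begin{lemm} \label{bruhat}
Let $k$ be a field, $x\in\fs(k)$ and $g\in G(k)$. If $g^{-1}x\in\fp$, then
$g\in U(k)P(k)$.
\end{lemm}

\begin{proo}
By the Bruhat decomposition, $g\in u\dot wP(k)$ with $u\in U(k)$ and $w\in W$.
Then $u^{-1}x$ lies in $\fs\cap\dot w\fp$. As $\dot w\fp$ is a sum of $\ft$ and of
root spaces, it contains all the simple root spaces. Hence
$B\subset\dot wP\dot w^{-1}$, and so $\dot w\in P$.
\end{proo}

\section{The stack $\fc$}
\label{stack}

\subsection{Levi subgroups}
\label{levi}

The stack $\fc$ is smooth over $\bZ$ of relative dimension $r$, since $\fs$ and
$U$ are smooth. As $U$ is an iterated extension of additive groups, every object
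of $\fc$ over an affine scheme lifts to $\fs$.

\begin{prop} \label{finite}
For every standard parabolic subgroup $P=MV$ there is an isomorphism
$$
\fc_M\simeq\fc\times_{[\fg/G]}[\fp/P].
$$
The resulting morphism $\nu_M:\fc_M\to\fc$ is representable and finite locally
free of degree $|W|/|W_M|$. The diagonal of $\fc$ is finite.
\end{prop}

\begin{proo}
The fibre product is $[X/U]$, where $X\subset\fs\times G/P$ is the closed
subscheme of pairs $(x,gP)$ with $g^{-1}x\in\fp$. By lemma~\ref{bruhat}, $X$ lies
over the open cell $U/U_M$. Hence $X=U\times^{U_M}(\fs\cap\fp)$. The projection
$\fp\to\fm$ identifies $\fs\cap\fp$ with $\fs_M$, which gives the isomorphism.

The scheme $X$ is an affine space of the same dimension as $\fs$, and it is proper
over $\fs$. It is therefore finite and flat over $\fs$. The degree is computed at
a regular semisimple point in characteristic $0$.

For $P=B$ we obtain a finite locally free cover $\nu:\ft\to\fc$, given by
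$t\mapsto e+t$. The scheme $\ft\times_\fc\ft$ is finite over $\ft$, hence over
$\ft\times\ft$. By descent the diagonal of $\fc$ is finite.
\end{proo}

\subsection{Extension of morphisms}

\begin{lemm} \label{rigid}
Let $X$ be a normal noetherian scheme and let $a,b\in\fc(X)$. Every isomorphism
between $a$ and $b$ over the generic points of $X$ extends uniquely to $X$.
\end{lemm}

\begin{proo}
The scheme of isomorphisms is finite over $X$, and $X$ is normal.
\end{proo}

Consequently, if $X$ is smooth over $\bZ$, a morphism $X_\bQ\to\fc_\bQ$ has at
most one extension to $X$, up to unique isomorphism. Moreover the existence of an
extension is local on $X$ for the smooth topology, because the descent data are
supplied by the lemma.

For the next statement we need the following theorem of Andr\'e
\cite[\S0.7]{An}, a consequence of the existence of big Cohen--Macaulay algebras:
{\em if $R$ is a regular local ring and $R\subset R_1$ is a finite extension, then
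some $R_1$-algebra is faithfully flat over $R$.}

\begin{prop} \label{purity}
Let $X$ be a regular noetherian scheme and $j:X^\circ\to X$ an open immersion
whose complement has codimension at least $2$. Then every morphism
$X^\circ\to\fc$ extends to $X$.
\end{prop}

\begin{proo}
Embed $G$ in $GL_n$ and put $Y=GL_n\times^U\fs$, so that $\fc=[Y/GL_n]$. The
cover $\nu$ factors through $\fs$, so $Y\times_\fc\ft=GL_n\times\ft$. Thus $Y$ is
the quotient of an affine scheme by a finite locally free equivalence relation,
and $Y$ is affine.

A morphism $X^\circ\to\fc$ consists of a vector bundle $\cV$ of rank $n$ and a
section of the associated bundle with fibre $Y$. If $j_*\cV$ is locally free, the
section extends, since $Y$ is affine and $j_*\cO=\cO_X$.

To see that $j_*\cV$ is locally free we may take $X=\Spec R$ local. The bundle
$\cV$ is trivial on the finite cover $X^\circ\times_\fc\ft$ of $X^\circ$. By
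Zariski's main theorem this cover is the restriction of a finite cover
$\Spec R_1\to X$. Let $R'$ be an $R_1$-algebra which is faithfully flat over $R$.
Then $\cV$ is trivial on $X^\circ_{R'}$, and flat base change gives
$$
\Gamma(X^\circ,\cV)\otimes_RR'\simeq\Gamma(X^\circ_{R'},\cO)^n
=\Gamma(X^\circ,\cO)^n\otimes_RR'=R'^{\,n}.
$$
Hence $\Gamma(X^\circ,\cV)$ is free.
\end{proo}

\section{The characteristic morphism}
\label{char}

\subsection{Construction}

\begin{theo} \label{chi}
The map $\chi_\bQ$ extends uniquely to a morphism $\chi:\fg\to\fc$. It is flat,
$G_{\ad}$-invariant and $\Gm$-equivariant, and $\chi\circ\kappa\simeq\mathrm{id}$.
For every standard parabolic subgroup, the restriction of $\chi$ to $\fp$ is
isomorphic to the composite
$$
\fp\longrightarrow\fm\stackrel{\chi_M}{\longrightarrow}\fc_M
\stackrel{\nu_M}{\longrightarrow}\fc .
$$
\end{theo}

\begin{proo}
Assume first that $G$ is root-smooth. Let $\Omega\subset G\times\fs$ be the open
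set where the action map to $\fg$ is smooth, and let $\fg^\circ$ be its image.

Let $t$ be a geometric point of $\ft$ at which no $d\alpha$ vanishes. Then
$\ad(e+t)$ is bijective on $\fn$, so $[\fg,e+t]+\fb^-=\fg$, and
$(1,e+t)\in\Omega$. Hence $\fg^\circ$ meets every fibre of $\fg\to\Spec\bZ$.
Together with Kostant's result over $\bQ$, this shows that the complement of
$\fg^\circ$ has codimension at least $2$.

On $\Omega$, the projection to $\fs\to\fc$ extends the pullback of $\chi_\bQ$. By
lemma~\ref{rigid} it descends to $\fg^\circ$, and by proposition~\ref{purity} it
extends to $\fg$.

For general $G$, restrict the morphism $\fg'\to\fc'$ to $\fg$. The restriction
lands in the closed substack $\fc$, because it does so over $\bQ$.

Uniqueness, invariance, equivariance and the two isomorphisms hold over $\bQ$.
They concern morphisms from smooth $\bZ$-schemes, so they hold over $\bZ$ by
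lemma~\ref{rigid}.

Finally, over an algebraically closed field every element of $\fg$ is conjugate
into $\fb$ \cite[14.25]{Bo}. Since $\nu$ is finite, a fibre of $\chi$ is covered by
the conjugates of finitely many sets $t+\fn$. Its dimension is thus at most
$2\dim\fn=\dim\fg-r$, and $\chi$ is flat.
\end{proo}

\subsection{Regular elements}

We define $\fg^\reg$ as the image of the action map $G\times\fs\to\fg$. It contains
the regular semisimple elements. We use the theorem of Springer and Keny
\cite{Sp}, \cite{Ke} that $G_e$ has dimension $r$ in every characteristic.

\begin{prop} \label{gerbe}
The morphism $\kappa$ is flat, so $\fg^\reg$ is open. There is a flat commutative
affine group scheme $J$ over $\fc$ such that $[\fg^\reg/G]$, viewed over $\fc$ by
means of $\chi$, is the classifying stack of $J$. The fibre of $\nu^*J$ at $t$ is
$B_{e+t}$. In particular, $J_{\chi(x)}$ is a torus if $x$ is regular semisimple.
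\end{prop}

\begin{proo}
Since $\nu$ is faithfully flat, for the first claim it suffices to show that
$G\times\ft\to\fg$, $(g,t)\mapsto g(e+t)$, is flat. On a fibre, $t$ takes finitely
many values, because $\chi(e+t)\simeq\nu(t)$. So the fibre is a finite union of
cosets of groups $G_{e+t}$. Contracting $t$ to $0$ gives
$\dim G_{e+t}\le\dim G_e=r$, whence flatness.

Thus $\kappa:\fc\to[\fg^\reg/G]$ is both an fppf cover and a section of $\chi$. The
two projections of $J:=\fc\times_{[\fg/G]}\fc$ to $\fc$ are identified by $\chi$. So
the groupoid $J$ is a flat group over $\fc$, with classifying stack
$[\fg^\reg/G]$. Its fibre at $x\in\fs$ is the kernel of the map $G_x\to U_x$ induced
by $\chi$, so it is affine. By proposition~\ref{finite},
$$
\nu^*J=\ft\times_{[\fg/G]}\fc=\ft\times_{[\fb/B]}\ft .
$$
If $b\in B$ and $b(e+t)=e+t'$, then $t=t'$. So the right hand side is the
stabilizer of $e+t$ in $B$. This is a torus when no $d\alpha(t)$ vanishes. Being
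flat and generically a torus, $J$ is commutative.
\end{proo}

\begin{prop}
For every ring $A$, the coarse moduli space of $\fc_A$ is $\fg_A/G$.
\end{prop}

\begin{proo}
The stack $\fc_A$ is the quotient of $\ft_A$ by a finite locally free groupoid, so
its coarse space is the spectrum of $\Gamma(\fc_A,\cO)$. The map
$\kappa^*:A[\fg]^G\to\Gamma(\fc_A,\cO)$ is surjective because
$\kappa^*\chi^*=\mathrm{id}$. It is injective because $G\times\fs\to\fg^\reg$ is
faithfully flat and $\fg^\reg$ is dense in every fibre of the smooth scheme $\fg$.
\end{proo}

\subsection{Torsion primes}

The group scheme $\Sigma=U_e$ is finite and is contracted by $\Gm$. Its fibres are
therefore infinitesimal.

\begin{prop} \label{torsion}
For a prime $p$, the following conditions are equivalent:

{\rm (a)} $p$ is not a torsion prime of $G$;

{\rm (b)} $\Sigma_{\bF_p}$ is trivial;

{\rm (c)} $\fc$ is an affine space over $\bZ_{(p)}$.
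\end{prop}

\begin{proo}
If $\fc$ is a scheme over $\bZ_{(p)}$, then (b) holds. Conversely, (b) says that
$\ad e:\fu\to\fb^-$ is injective modulo $p$. Let $\mathfrak k$ be a graded
complement to its image over $\bZ_{(p)}$. The map $U\times(e+\mathfrak k)\to\fs$ is
equivariant for contracting actions of $\Gm$ and is \'etale at $(1,e)$. So it is an
isomorphism, which gives (c). Since (a) and (b) are the same for $G$ and $G'$, we
may now assume that $G$ is root-smooth.

Assume (a), and work over $\bZ_{(p)}$. By Demazure \cite{De}, $\ft/W$ is an affine
space, $\ft\to\ft/W$ is finite locally free of degree $|W|$, and the formation of
$\ft/W$ commutes with reduction modulo $p$. Comparing degrees, we see that $W$ acts
faithfully on $\ft_{\bF_p}$. Hence $\ft\to\ft/W$ is \'etale at the generic point of
$\ft_{\bF_p}$.

The finite morphism $\ft\times_\fc\ft\to\ft\times\ft$ factors through
$\ft\times_{\ft/W}\ft$, since it does so over $\bQ$. We obtain a morphism
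$$
\ft\times_\fc\ft\longrightarrow\ft\times_{\ft/W}\ft
$$
of finite locally free $\ft$-schemes which is an isomorphism over $\bQ$. It is also
an isomorphism above the generic point of $\ft_{\bF_p}$, where the target is normal.
So it is an isomorphism in codimension $1$, hence everywhere. Thus $\fc=\ft/W$.

Assume that $p$ is a torsion prime. By Steinberg \cite[3.14]{St}, there is
$t\in\ft(\overline\bF_p)$ such that $G_t$ is disconnected. The Jordan decomposition
shows that $e+t$ is $B$-conjugate to $x=t+n$ with $n\in\fn\cap\Lie G_t$. The group
$B_t$ is connected, so $G_t/B_t$ is a disjoint union of at least two flag varieties
of $G_t^0$. Each of them contains a point $gB_t$ with $g^{-1}n\in\fn$, and then
$g^{-1}x\in t+\fn$. By proposition~\ref{finite}, the fibre of $\nu$ at $\chi(x)$ has
two distinct points with the same image in $\ft$. Hence $\fc$ is not a scheme.
\end{proo}

This completes the proof of theorem 1.

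\section{Orbits over function fields}
\label{fields}

In this section $k$ is an algebraically closed field and $F$ is the function field
of a curve over $k$.

\subsection{Comparison with the slice}

\begin{lemm} \label{cartan}
Assume that $G$ is root-smooth. Let $x\in\fg(F)$ and $z\in\fs(F)$ have isomorphic
images in $\fc(F)$. Then there are $g_1,g_2\in G(F)$ and $\lambda\in X_*(T)$ such
that the following two limits exist and are equal:
$$
\lim_{a\to0}\lambda(a)^{-1}g_1x=\lim_{a\to0}\lambda(a)g_2z .
$$
\end{lemm}

\begin{proo}
Choose a regular semisimple $t\in\ft(k)$ and put $x_\epsilon=x+\epsilon t$, where
$\epsilon$ is a variable. The discriminant of $x_\epsilon$ has nonzero leading
coefficient in $\epsilon$, so $x_\epsilon$ is regular semisimple over $F(\epsilon)$.
Lift $\chi(x_\epsilon)\in\fc(F[\epsilon])$ to $z_\epsilon\in\fs(F[\epsilon])$. After
conjugating by an element of $U(F)$, we may assume that $z_0=z$.

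By proposition~\ref{gerbe}, over $F(\epsilon)$ the elements $x_\epsilon$ and
$z_\epsilon$ differ by a torsor under a torus. The field
$F\otimes_k\overline{k(\epsilon)}$ is $C_1$ by Tsen's theorem, and torsors under
tori over such a field are trivial \cite[X, \S7]{Se}. So $x_\epsilon$ and
$z_\epsilon$ are conjugate over $F\otimes_kk'$ for some finite extension
$k'/k(\epsilon)$.

Completing $k'$ at a place above $\epsilon=0$ embeds $F\otimes_kk'$ in $F((s))$,
with $\epsilon\in s\,k[[s]]$. The Cartan decomposition of $G(F((s)))$ now gives
$\gamma_1,\gamma_2\in G(F[[s]])$ and $\lambda\in X_*(T)$ with
$$
\gamma_1x_\epsilon=\lambda(s)\gamma_2z_\epsilon .
$$
Let $X_i$ and $Z_i$ be the components of $\lambda$-weight $i$ of $\gamma_1x_\epsilon$
and $\gamma_2z_\epsilon$. They are defined over $F[[s]]$, and $X_i=s^iZ_i$. Modulo
$s$ we get $X_i=0$ for $i>0$, $Z_i=0$ for $i<0$, and $X_0=Z_0$. We take for
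$g_1,g_2$ the reductions of $\gamma_1,\gamma_2$.
\end{proo}

\subsection{Classification}

A subset of $\fg(F)$ is {\em cocharacter-closed} if it contains the limits of its
elements along the $F$-cocharacters of $G_{\ad}$, whenever these limits exist. By
\cite[Theorem 1.3]{BHMR}, the cocharacter-closure of any $G_{\ad}(F)$-orbit contains
a unique cocharacter-closed orbit.

\begin{theo} \label{orbits}
{\rm (1)} For every $x\in\fg(F)$ there are a standard parabolic subgroup $P=MV$ and
$g\in G_{\ad}(F)$ such that $gx\in\fs_M(F)+\fv(F)$.

{\rm (2)} The morphism $\chi$ induces a bijection from the cocharacter-closed
$G_{\ad}(F)$-orbits in $\fg(F)$ to the isomorphism classes in $\fc(F)$.
\end{theo}

\begin{proo}
Both statements for $G$ follow from those for $G'$, so we assume that $G$ is
root-smooth. Given $x$, lift $\chi(x)$ to $z\in\fs(F)$ and apply
lemma~\ref{cartan}.

(1) We show by induction on $\dim G$ that one can take $g\in G(F)$. If $\lambda$ is
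central, then $x$ is conjugate to $z$. Otherwise $x$ is conjugate into a proper
standard parabolic subalgebra, and we apply the induction hypothesis to its Levi
component.

(2) By theorem~\ref{chi}, the class of $\chi(x)$ is unchanged by conjugation and by
limits along cocharacters. For $z\in\fs(F)$, the cocharacter-closed orbit in the
closure of the orbit of $z$ therefore has the same image as $z$. This proves
surjectivity. If the orbit of $x$ is cocharacter-closed and $\chi(x)\simeq\chi(z)$,
then lemma~\ref{cartan} places $x$ in the cocharacter-closure of the orbit of $z$.
This determines the orbit of $x$.
\end{proo}

\section{The Hitchin morphism}
\label{hitchin}

We keep the notations $S,C,L,g$ of the introduction. A {\em Higgs bundle} is a
$G$-bundle $E$ on $C$ with a section $\varphi$ of $\fg_E\otimes L$. These objects
form an algebraic stack $\cM$, which is affine and of finite type over $\Bun_G$. We
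write $\cM_d$ for the part of degree $d$.

\subsection{The Hitchin base}

The actions of $\Gm$ in subsection~\ref{notations} allow us to twist by $L$. We
obtain a stack $\fc^L=[\fs^L/U^L]$ over $C$. The {\em Hitchin base} $\cA$ is the
$S$-stack of its sections. Since $\chi$ is equivariant, it defines $h:\cM\to\cA$.

\begin{prop} \label{base}
The stack $\cA$ is algebraic and of finite type over $S$, with finite diagonal. It
is smooth if $\deg L>\max(0,2g-2)$.
\end{prop}

\begin{proo}
The group $U^L$ is an iterated central extension of sums of positive powers of $L$.
So the stack of $U^L$-torsors on $C$ is algebraic of finite type, and $\cA$ is
affine and of finite type over it. The diagonal of $\cA$ is affine and of finite
type. It satisfies the valuative criterion of properness by lemma~\ref{rigid},
because $C_R$ is normal for a discrete valuation ring $R$. Hence it is finite.

Under the last hypothesis, $H^1(L^j)=0$ on the fibres for all $j\ge1$. Then $\cA$ is
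the quotient of the smooth scheme of sections of $\fs^L$ by the smooth group of
sections of $U^L$.
\end{proo}

\subsection{Extension of Higgs bundles}

\begin{theo} \label{extension}
Let $R$ be a discrete valuation ring over $S$ with fraction field $K$. Let
$a\in\cA(R)$ and $(E,\varphi)\in\cM(K)$, with an isomorphism
$h(E,\varphi)\simeq a_K$. After a finite extension of $K$, and a corresponding
extension of $R$, the pair $(E,\varphi)$ extends to an object of $\cM(R)$ above $a$.
\end{theo}

\begin{proo}
Let $\cO$ be the local ring of $C_R$ at the generic point of the special fibre. A
uniformizer $\pi$ of $R$ is a uniformizer of $\cO$, and this remains so when we
extend $R$. Trivialize $L$ over $\cO$.

The bundle $E$ is trivial over $\overline K(C)$ \cite{DS}, and we view $\varphi$ as
an element of $\fg(\overline K(C))$. Put $F=K(C)$. By theorem~\ref{orbits}(1),
after a finite extension of $K$ there is $\gamma\in G_{\ad}(F)$ with
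$$
\gamma\varphi=z+v,\qquad z\in\fs_M(F),\quad v\in\fv(F).
$$

By theorem~\ref{chi}, $\nu_M(\chi_M(z))\simeq\chi(\varphi)\simeq a_F$. Since $\nu_M$
is finite and $a$ is defined over $\cO$, the object $\chi_M(z)$ extends to
$\fc_M(\cO)$. This extension lifts to $\fs_M(\cO)$. So, after multiplying $\gamma$
by an element of $U_M(F)$, we may assume that $z\in\fs_M(\cO)$.

Let $\mu$ be a central cocharacter of $M$ with positive weights on $\fv$.
Multiplying $\gamma$ by a large power of $\mu(\pi)$ leaves $z$ unchanged and moves
$v$ into $\fv(\cO)$. Now $\gamma\varphi\in\fg(\cO)$.

The group $G_{\ad}(F)$ is the product of $T_{\ad}(F)=T_{\ad}(\cO)T_{\ad}(K)$ and of
the image of $G(F)$. An element of $T_{\ad}(K)$ lifts to $T$ over a finite extension
of $K$. So we may assume that $\gamma\in G(F)$. In other words, $\varphi$ is
integral over $\cO$ in some trivialization of $E$ over $F$.

This trivialization extends $(E,\varphi)$ to the complement of finitely many closed
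points of the regular surface $C_R$. The bundle extends across these points by
\cite[6.13]{CS}, and so does $\varphi$. By lemma~\ref{rigid}, the given isomorphism
with $a_K$ extends over $R$.
\end{proo}

\subsection{Canonical reductions}

We now set up Harder--Narasimhan theory in the weak form that is valid in all
characteristics. Let $\Lambda$ be the $\bQ$-span of the coroots, with the scalar
product $(\lambda,\mu)=\sum_\beta\beta(\lambda)\beta(\mu)$, the sum being over all
roots.

Let $(E,\varphi)$ be a Higgs bundle over an algebraically closed field. A reduction
$E_P$ to a standard parabolic subgroup is {\em compatible} if $\varphi$ lies in
$\fp_E\otimes L$. Its {\em slope} is the element $\delta\in\Lambda$ that is killed by
the roots of $M$ and satisfies $\psi(\delta)=\deg E_P(\psi)$ for the characters
$\psi$ of $P$ in the span of the roots.

A {\em filtration} is a dominant $\lambda\in\Lambda$ together with a compatible
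reduction to $P_\lambda$. It is determined by its restriction to the generic point
of the curve. Its weight is
$$
\wt=(\lambda,\delta)=\sum_ii\,\deg\gr^i\fg_E .
$$
We let $\iota(E,\varphi)$ be the supremum of $0$ and of the ratios $\wt/|\lambda|$.
The Higgs bundle is {\em semistable} if $\iota(E,\varphi)=0$; this is the usual
definition. For dominant $\delta$, let $\cS_\delta$ be the stack of Higgs bundles
with a compatible reduction to $P_\delta$ of slope $\delta$. It is representable,
separated and of finite type over $\cM$.

\begin{lemm} \label{HN}
Let $c\ge0$.

{\rm (1)} The locus $\cM^{\le c}$ where $\iota\le c$ is open, and $\cM^{\le c}_d$ is
of finite type. The values of $\iota$ form a discrete set.

{\rm (2)} If $c>0$, the morphism $\coprod_{|\delta|=c}\cS_\delta\to\cM$ is finite and
injective on geometric points over $\cM^{\le c}$. Its image there is the locus
$\iota=c$.

{\rm (3)} For such a point, the Higgs bundle $\gr(E,\varphi)$ induced from the Levi
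quotient of the reduction also has $\iota=c$.
\end{lemm}

\begin{proo}
{\em Existence of a maximum.} Take a compatible reduction to $P$, of slope $\delta$.
Let $\delta'$ be the projection of $\delta$ on the cone of dominant $\lambda$ with
$P_\lambda\supset P$. If $\delta'\neq0$, the maximum of $(\lambda,\delta)/|\lambda|$ on
this cone is $|\delta'|$, attained only on the ray of $\delta'$; otherwise the ratio
is never positive. The induced reduction to $P_{\delta'}$ has slope $\delta'$. So
$\iota(E,\varphi)$ is the supremum of $|\delta|$ over those $\cS_\delta$ whose image
contains $(E,\varphi)$.

These $\delta$ are dominant and lie in a fixed lattice. In a bounded family, the
degree of the subbundle $\fv_E\subset\fg_E$ is bounded above, so only finitely many
$\delta$ occur. Hence the supremum is attained, $\iota$ is constructible, and its
values are discrete.

{\em Uniqueness.} Two filtrations are given generically by rational cocharacters
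$\lambda,\mu$ of one split maximal torus. The cocharacter $\lambda+\mu$ again defines
a compatible filtration. Let $(F^i)$ and $(F'^j)$ be the two filtrations of $\fg_E$.
The filtration by the subsheaves $\sum_{i+j\ge l}F^i\cap F'^j$ has weight
$\wt(\lambda)+\wt(\mu)$, and its saturation is the filtration defined by
$\lambda+\mu$. Therefore $\wt(\lambda+\mu)\ge\wt(\lambda)+\wt(\mu)$. By strict
convexity of the norm, a filtration with maximal positive ratio is unique up to
scaling.

{\em Specialization.} Take a Higgs bundle over a discrete valuation ring, with a
point of $\cS_\delta$ on the generic fibre. Consider the closure in $E/P_\delta$ of
the corresponding section. Its special fibre consists of a section, which is a
compatible reduction, and of vertical curves. For $\lambda=\delta$, the weight is a
negative multiple of the degree with respect to a relatively ample line bundle on
$E/P_\delta$. So the special reduction has weight at least $|\delta|^2$. If equality
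holds there is no vertical curve, and the reduction extends over the valuation ring.

It follows that $\iota$ does not decrease under specialization, so $\cM^{\le c}$ is
open. It also follows that $\cS_\delta$ is proper over $\cM^{\le|\delta|}$. Together
with uniqueness, this proves (2).

{\em Boundedness.} Choose a reduction of $E$ to $B$ for which $\deg\fn_E$ is maximal.
For a simple root $\alpha$, the reductions that induce the same reduction to the
minimal parabolic subgroup of $\alpha$ are the sections of a $\mathbb P^1$-bundle. By
Riemann--Roch and maximality, $\deg E_B(\alpha)\ge-2g$.

Suppose that $\deg E_B(\alpha)$ is very large for one $\alpha$. Then so is the degree
of every positive root involving $\alpha$. For the maximal parabolic subgroup $P$
omitting $\alpha$, we get $H^0((\fg/\fp)_E\otimes L)=0$. The reduction to $P$ is thus
compatible, and it forces $\iota>c$. So on $\cM^{\le c}_d$ the degree of $E_B$ takes
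finitely many values. The $B$-bundles of a given degree form a stack of finite type,
which proves (1).

{\em Proof of (3).} Let $E_P$ be the maximal reduction, with slope $\delta$ and Levi
bundle $E_M$. Clearly $\iota(\gr(E,\varphi))\ge c$. By uniqueness, the maximal
filtration of $\gr(E,\varphi)$ is stable under the central torus of $M$, which acts by
automorphisms. So it is given generically by a rational cocharacter $\mu$ of $M$.

Write $\mu=\mu_0+\mu_1$, with $\mu_0$ central in $M$ and $\mu_1$ in its derived group.
Then $\wt(\mu)=(\mu_0,\delta)+\wt(\mu_1)$. For small $\epsilon>0$, the cocharacter
$\delta+\epsilon\mu_1$ defines a filtration of $(E,\varphi)$ refining $E_P$. It has
weight $c^2+\epsilon\wt(\mu_1)$ and norm $c+O(\epsilon^2)$. By maximality
$\wt(\mu_1)\le0$. Hence $\wt(\mu)\le c|\mu|$.
\end{proo}

\subsection{Semistable reduction}

In small characteristic the finite morphism of lemma~\ref{HN}(2) need not be an
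immersion, whereas the general theorem of \cite{AHH} assumes that it is. The next
lemma takes the place of that assumption. For a cocharacter $\lambda$ acting on a
scheme $Z$, the {\em attractor} is the scheme of points $z$ for which
$\lim_{a\to0}\lambda(a)z$ exists. It is affine over the fixed locus.

\begin{lemm} \label{langton}
Let $R$ be a discrete valuation ring with algebraically closed residue field $k$.
Let $H=GL_q$ act on an integral quasi-projective $R$-scheme $Z$ with a linearized
ample line bundle. Let $Z^+$ be a connected component of the attractor of a
cocharacter $\lambda$ of $H$, and let $z_0\in Z^+(k)$ be fixed by $\lambda$. Assume
that
$$
\sigma:H\times^{P_\lambda}Z^+\longrightarrow Z
$$
is finite and injective on geometric points, and that its image contains an
$H$-stable neighbourhood of $z_0$ in $Z_k$. Then $\sigma$ is surjective.
\end{lemm}

\begin{proo}
Let $N$ be the unipotent radical of $P_{-\lambda}$, of relative dimension $n$. Then
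$N\times Z^+$ is a $\lambda$-stable open subscheme of the source of $\sigma$.

Let $\Gamma\subset Z_k$ be the set of points $z$ with
$\lim_{a\to\infty}\lambda(a)z=z_0$. It lies in the image of $\sigma$. Since $\sigma$ is
finite and injective, the preimage of $\Gamma$ consists of the points that tend to
$(1,z_0)$ as $a\to\infty$. This set is $N_k\times\{z_0\}$. Hence $\dim\Gamma=n$.

Choose a $\lambda$-stable affine neighbourhood $\Spec A$ of $z_0$. Grade $A$ so that
the attractor is the zero locus of $A_{<0}$. As $\Gamma$ is a cone of dimension $n$,
there are homogeneous $f_1,\dots,f_n\in A_{<0}$ whose only common zero on $\Gamma$ is
$z_0$. Put $A'=A/(f_1,\dots,f_n)$.

The fibre of $\Spec A\to\Spec A_0$ through $z_0$ is the union of $\Gamma$ and of the
points attracted to $z_0$. So $A'_{<0}$ vanishes on the corresponding fibre of
$\Spec A'$. This means that the projective $A_0$-scheme $\mathrm{Proj}\,A'_{\le0}$ has
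empty fibre at the image of $z_0$. After localizing $A_0$ it is empty, and the
elements of $A'_{<0}$ are nilpotent.

Thus, near $z_0$, the attractor is set-theoretically defined by $n$ equations. By
Krull's theorem,
$$
\dim\cO_{N\times Z^+,(1,z_0)}=n+\dim\cO_{Z^+,z_0}\ge\dim\cO_{Z,z_0}.
$$
Since $\sigma$ is finite and $Z$ is integral, $\sigma$ is dominant, hence surjective.
\end{proo}

Put $\Theta=[\bA^1/\Gm]$. We recall the description of morphisms from $\Theta$ to a
quotient stack (\cite[\S1.4]{HL}, \cite[\S1]{He2}). The stack $\Map(\Theta,[Z/H])$ is
the disjoint union, over the conjugacy classes of cocharacters $\lambda$, of the
quotients by $P_\lambda$ of the attractors of $\lambda$. Applied to $[\fg/G]$, this
shows that $\Map(\Theta,\cM)$ classifies Higgs bundles with a dominant cocharacter
$\lambda$ of $T$ and a compatible reduction to $P_\lambda$. Evaluation at $1$ gives
$(E,\varphi)$, and evaluation at $0$ gives $\gr(E,\varphi)$.

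\begin{theo} \label{ssred}
The morphism $h:\cM^{ss}_d\to\cA$ is of finite type and universally closed.
\end{theo}

\begin{proo}
It is of finite type by lemma~\ref{HN}(1). We check the valuative criterion for
discrete valuation rings, allowing arbitrary extensions of them. By
theorem~\ref{extension}, we may start from an object of $\cM_d(R)$ with semistable
generic fibre. It suffices to find another model of this generic fibre whose special
fibre is semistable: the new model has the same image in $\cA(R)$ by
lemma~\ref{rigid}. We may assume that $S=\Spec R$ and that the residue field $k$ is
algebraically closed.

Let $\cZ\subset\cM_d$ be the reduced closure of the given generic point. Its special
fibre is not empty. Let $c$ be the minimum of $\iota$ on $\cZ_k$. If $c=0$, the
generic point specializes to a semistable point of the special fibre. This
specialization is realized over an extension of $R$, and we are done.

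Assume that $c>0$, and put $\cZ^\circ=\cZ\cap\cM^{\le c}$. This is an integral stack
of finite type. For an embedding $G\subset GL_m$, the morphism $\cM\to\Bun_{GL_m}$ is
affine. The usual Quot scheme presentation therefore gives $\cZ^\circ=[Z/H]$, with $Z$
and $H$ as in lemma~\ref{langton}. Put
$$
\cS=\coprod_{|\delta|=c}\cS_\delta\times_\cM\cZ^\circ .
$$
By lemma~\ref{HN}(2), the morphism $\cS\to\cZ^\circ$ is finite and injective on
geometric points. Its image contains $\cZ^\circ_k$ and does not contain the generic
point, which is semistable.

Replace each $\delta$ by a multiple in $X_*(T)$. A point of $\cS$ then defines a
morphism $\Theta\to\cM$. This morphism lands in $\cZ$ because $\cZ$ is closed, and in
$\cM^{\le c}$ by lemma~\ref{HN}(3). Thus $\cS$ is open and closed in
$\Map(\Theta,\cZ^\circ)$.

Choose a connected component of $\cS$ with nonempty special fibre. It has the form
$[Z^+/P_\lambda]$, and $Z^+(k)$ contains a fixed point $z_0$. The images of the other
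components are closed and do not contain $z_0$. So the hypotheses of
lemma~\ref{langton} hold, and $\cS\to\cZ^\circ$ is surjective. This is a
contradiction.
\end{proo}

\section{The classical Hitchin morphism at torsion primes}
\label{classical}

In this section $S=\Spec k$, with $k$ algebraically closed of characteristic $p$. The
classical Hitchin base $\cA^{cl}$ is the scheme of sections of the twist of $\fg_k/G$
by $L$. The classical Hitchin morphism is the composite of $h$ with
$\cA\to\cA^{cl}$.

\subsection{Preliminary case: $PGL_n$}

For $GL_n$, companion matrices identify $\fc$ with the space $\bA^n$ of monic
polynomials of degree $n$. The slice of $PGL_n$ is the quotient of that of $GL_n$ by
the scalar matrices. Hence, for $PGL_n$,
$$
\fc=[\bA^n/\mathbb G_a],
$$
where $\mathbb G_a$ acts by translation of the variable.

Take $n=p$. The stabilizer of $X^p$ is $\Sigma=\alpha_p$. The spectral curves
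$X^p=b$, for $b\in H^0(L^p)$, all lie above the origin of $\cA^{cl}$. Two of them
define the same point of $\cA$ only if the sections $b$ differ by a $p$-th power. So,
for $\deg L$ large, the classical nilpotent cone maps onto a positive-dimensional
affine family in $\cA$. The same mechanism works at every torsion prime.

\subsection{The general case}

\begin{theo} \label{failure}
Assume that $\deg L$ is even, positive and at least $2g-2$. Then
$\cM^{ss}_d\to\cA^{cl}$ is universally closed for all $d$ if and only if $p$ is not a
torsion prime of $G$.
\end{theo}

\begin{proo}
If $p$ is not a torsion prime, then $\cA=\cA^{cl}$ by proposition~\ref{torsion}, and
theorem~\ref{ssred} applies. Assume that $p$ is a torsion prime.

{\em A line in $\cA$.} By proposition~\ref{torsion}, $\Lie\Sigma_k\neq0$. It is graded
in positive degrees. A nonzero element of maximal degree $j$ has zero $p$-th power,
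so it generates a $\Gm$-stable subgroup $\alpha_p\subset\Sigma_k$. The twist of this
subgroup by $L$ is the kernel of the Frobenius map $L^j\to L^{jp}$. Riemann--Roch
gives
$$
h^0(L^{jp})=jp\deg L+1-g>j\deg L+2-g\ge h^0(L^j).
$$
So there is $b\in H^0(L^{jp})$ which is not a $p$-th power.

For $s\in\bA^1$, the equation $y^p=sb$ defines a torsor under the twist of
$\alpha_p$. Composing with $B\alpha_p\to B\Sigma_k\to\fc_k$ gives a point
$a_s\in\cA$. Its image in $\cA^{cl}$ is $0$. Note that $B\alpha_p\to\fc_k$ is
representable and finite, because the $U$-orbit of $e$ is closed.

{\em Semistable Higgs bundles above it.} Choose a square root of $L$. Since
$2\check\rho$ is a cocharacter of $T$, the twist of $\kappa$ is defined, and it gives
a section $\kappa_L:\cA\to\cM$ of $h$. We have $\kappa_L(a_0)=(E_0,e)$, where $E_0$
is induced from a $T$-bundle on which every simple root has degree $-\deg L$.

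The fibre of $\nu_M$ at $e$ is finite and is contracted by $\Gm$, so it has a single
point. Hence the only compatible reductions of $(E_0,e)$ are the standard ones, and
these have negative weight. Thus $(E_0,e)$ is semistable. By openness,
$\kappa_L(a_s)$ is semistable over the field $k(s)$.

{\em Absence of a limit.} Suppose that the classical Hitchin morphism is universally
closed. Then $\kappa_L(a_s)$ extends over a discrete valuation ring $R$ dominating
the local ring of $\mathbb P^1$ at $s=\infty$. So $a_s$ extends to $\cA(R)$.

Let $\cO$ be the local ring of $C_R$ at the generic point of the special fibre, and
let $F$ be its fraction field. Trivialize $L$ at the generic point of $C$. Since
$B\alpha_p\to\fc_k$ is finite, the torsor $y^p=sb$ extends to $\cO$. This means that
$sb\in\cO+F^p$. Differentiating relative to $R$ gives $s\,db\in\Omega^1_{\cO/R}$. But
$db$ is a nonzero differential on $C$, so it generates $\Omega^1_{\cO/R}$, while
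$s\notin\cO$. This is a contradiction.
\end{proo}

\end{document}
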